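\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\g}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\fib}{\operatorname{fib}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Characters of simple affine vertex algebras]{On characters and homology of $L_\kappa(\mathfrak g)$ at non-admissible levels}
\author{Claude}
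\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kappa$ be a noncritical level at which the universal affine vertex algebra $V^\kappa(\g)$ of a simple Lie algebra $\g$ is reducible. For every such $\g$ and $\kappa$ we prove a closed formula for the character of the simple quotient $L_\kappa(\g)$, and hence for all conformal weight spaces of the maximal ideal. The coefficients are integrals of explicit characters over a compact group centralizing a nilpotent element. In types $B$ and $C$ they are integrals of classical characters over products of orthogonal and symplectic groups. Furthermore, we determine the total homology of $t^{-1}\g[t^{-1}]$ with coefficients in $L_\kappa(\g)$, compute the sum of the squares of its graded multiplicities, and show that each homology group is finite-dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

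Let $\g$ be a complex simple Lie algebra of rank $n$, with dual Coxeter number $\mathbf h^\vee$ and lacing number $r^\vee$, and give its long roots squared length $2$. For $\kappa\ne-\mathbf h^\vee$ write $V^\kappa(\g)$ for the universal affine vertex algebra, $N_\kappa(\g)$ for its maximal ideal, and $L_\kappa(\g)$ for the quotient. Gorelik and Kac \cite{GK} proved that $N_\kappa(\g)\ne0$ exactly when
\begin{equation}\label{level}
r^\vee(\kappa+\mathbf h^\vee)=p/q\quad\text{for coprime integers }p\ge2,\ q\ge1 .
\end{equation}
For large $p$ the level is admissible, and the character of $L_\kappa(\g)$ is given by the Kac--Wakimoto formula \cite{KW88}. For the other values of $p$, the theorem of Kashiwara and Tanisaki \cite{KT} expresses it through infinitely many inverse Kazhdan--Lusztig polynomials, which are defined by a recursion.

Explicit results at non-admissible levels are of three kinds. First, the lowest nonzero conformal weight space of $N_\kappa(\g)$, that is, the minimal singular vectors, was found by Jiang and Song \cite{JS} for simply-laced $\g$, by Jiang and Wu \cite{JW} in types $B$ and $C$, and by Jiang and Zhang in types $F_4$ and $G_2$ (see the introduction of \cite{JSW}). Second, Jiang, Song and Wu \cite{JSW} have determined the weights of a minimal generating set of $N_\kappa(\g)$ in all types; for type $A$ see also \cite{TypeA}. Third, the whole character is known at certain levels governed by the subregular cell of the affine Weyl group, by work of Kac and Wakimoto \cite{KW18}, Bezrukavnikov, Kac and Krylov \cite{BKK}, and Krylov and Suzuki \cite{KS}. A general relation between $L_\kappa(\g)$ and cells is conjectured in \cite{SYZ}.

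This paper gives the whole character for all $\g$ and all levels \eqref{level}. In Theorem~\ref{main} we write $\ch L_\kappa(\g)$ as a signed sum of characters of distinct Weyl modules, whose coefficients are integrals
\[
m(\xi)=\int_{F_P}\Theta_\xi(g)\,dg .
\]
Here $F_P$ is a compact group depending only on $\g$ and $p$, and $\Theta_\xi$ is given by a formula of Weyl type. No Kazhdan--Lusztig polynomial remains. Theorem~\ref{BC} is the form this takes in types $B$ and $C$. Thus we obtain every conformal weight space of $N_\kappa(\g)$ as a $\g$-module. The classification in \cite{JW} describes the first term after the vacuum in our formula.

Put $\widehat\g_-=t^{-1}\g[t^{-1}]$. The generators found in \cite{JSW} form the homology group $H_1(\widehat\g_-,L_\kappa(\g))$, and the higher groups record their syzygies. In Theorem~\ref{homology} we determine $\bigoplus_iH_i$ as a $\g$-module and express the sum of the squares of the graded multiplicities as a Molien integral. It follows that every $H_i$ is finite-dimensional, which \cite{JSW} proves for $i=1$. We do not determine the homological degree of each individual constituent.

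Our main external tool is the description of the Kazhdan--Lusztig basis by coherent sheaves on the nilpotent cone, conjectured by Ostrik \cite{Os} and proved by Bezrukavnikov \cite{Be06,Be09}. The idea of computing characters in a cell quotient by means of coherent sheaves comes from \cite{BKK}. The nilpotent orbit that we use, Lemma~\ref{cell}, and the idea of counting squares of multiplicities all appear in \cite{JSW} in the study of $H_1$. The new step is Proposition~\ref{coefficient}, which finds every coefficient of the character in the generic fibre of an explicit class.

The paper proceeds as follows. Section~2 collects the results that we quote. Section~3 proves the character formula, given a suitable pair of Levi subgroups. Section~4 constructs this pair and evaluates the formula in types $B$ and $C$, and Section~5 constructs it in the other types. Homology is treated in Section~6.

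\section{Preliminaries}

\subsection{Vacuum modules and integral Weyl groups}
We assume \eqref{level} throughout. Let $\Delta$, $W$ and $\rho$ be the root system, Weyl group and Weyl vector of $\g$, and let $\varepsilon$ be the sign character of $W$. A vector of weight $\mu$ and conformal weight $c$ contributes $e^{\mu-c\delta}$ to a character. Let $\widehat R=\prod_{\alpha>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha}$ be the affine denominator, and put
\[
E(\xi)=\sum_{w\in W}\varepsilon(w)e^{w\xi-\rho},\qquad
\wt(\xi)=\frac{r^\vee q}{2p}\bigl(\|\xi\|^2-\|\rho\|^2\bigr).
\]
The Weyl module induced from the finite-dimensional simple module $L_\g(\nu)$ has character $\widehat R^{-1}E(\nu+\rho)e^{-\wt(\nu+\rho)\delta}$.

For $\alpha\in\Delta$ set $p_\alpha=p/\gcd(p,r^\vee\|\alpha\|^2/2)$, and define
\[
\Phi=\{p_\alpha\alpha:\alpha\in\Delta\},\qquad \Gamma=\ZZ\Phi,\qquad \cW=\Gamma\rtimes W .
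\]
Then $\Phi$ is a root system, of the type dual to $\Delta$ if $r^\vee\mid p$ and of the same type otherwise. The pairing of $\xi+(\kappa+\mathbf h^\vee)\Lambda_0$ with $(\alpha+k\delta)^\vee$ is $\langle\xi,\alpha^\vee\rangle+2kp/(r^\vee q\|\alpha\|^2)$, and the integer values of the second summand form $p_\alpha\ZZ$. Hence the integral Weyl group of $\kappa\Lambda_0$, acting on finite parts of shifted weights, is $\cW$. Its simple reflections are those in the walls of the alcove $0<\langle\xi,\beta^\vee\rangle<1$ $(\beta\in\Phi^+)$. We write $t_\lambda\in\cW$ for translation by $\lambda\in\Gamma$.

Put
\[
\Phi_0=\{\beta\in\Phi:\langle\rho,\beta^\vee\rangle\in\ZZ\}
=\{p_\alpha\alpha:\ p\mid r^\vee(\rho|\alpha)\},\qquad a=|\Phi_0^+|,
\]
and let $W_0$ be the Weyl group of $\Phi_0$. The stabilizer of $\rho$ in $\cW$ is $\{t_{\rho-w\rho}w:w\in W_0\}$. The free $W$-orbits in $\cW\rho$ are therefore represented, once each, by
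\[
\Xi=\{\xi\in\rho+\Gamma:\ \langle\xi,\beta^\vee\rangle>0\text{ for all }\beta\in\Phi_0^+\}.
\]
We also set $A_\xi=\sum_{w\in W_0}\varepsilon(w)e^{w\xi}$.

\subsection{Hecke algebras and the Kashiwara--Tanisaki formula}
Let $\cH$ be the Hecke algebra of $\cW$ over $\ZZ[v^{\pm1}]$, with $(H_s+v)(H_s-v^{-1})=0$. Let $C_w\in H_w+\sum_zv\ZZ[v]H_z$ be its Kazhdan--Lusztig basis, and $\flat$ the linear anti-involution $H_w\mapsto H_{w^{-1}}$. Write $C_xC_{x'}=\sum_zh_{x,x',z}C_z$. We use the following properties of Lusztig's function $\mathbf a$ \cite[Chapters 13--15]{Lu03}.
\begin{itemize}
\item The polynomial $h_{x,x',z}$ is invariant under $v\mapsto v^{-1}$ and has degree at most $\mathbf a(z)$.
\item On the longest element of a finite standard parabolic subgroup, $\mathbf a$ equals the length.
\item The right cell of $x'$ contains a unique distinguished involution $d$, and the coefficient of $v^{\mathbf a(d)}$ in $h_{x,x'^{-1},d}$ is $\delta_{x,x'}$.
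\end{itemize}

Let $\xi_0$ be the point of $\cW\rho$ in the closed fundamental alcove, $W_J$ its stabilizer, and $w_J$ the longest element of $W_J$. Then $\ell(w_J)=a$, and $C_{w_J}^2=[W_J]C_{w_J}$ with $[W_J]=\sum_{u\in W_J}v^{a-2\ell(u)}$. Let $X$ be the set of $x\in\cW$ that are shortest in $Wx$ and longest in $xW_J$. The map $x\mapsto x\xi_0$ is a bijection from $X$ to the strictly dominant points of $\cW\rho$, and
\[
\ell(x)=\sum_{\beta\in\Phi^+}\lfloor\langle x\xi_0,\beta^\vee\rangle\rfloor\qquad(x\in X).
\]
Define $y\in X$ by $y\xi_0=\rho$. Since $x\xi_0-\rho$ is dominant, $\ell(x)\ge\ell(y)$ for all $x\in X$.

Let $\cM$ be the image of $\cH C_{w_J}$ in the antispherical module $\cH/\sum_sC_s\cH$, where $s$ runs over the simple reflections of $W$. It has the two bases $N_x=H_{xw_J}C_{w_J}$ and $C_x$, indexed by $x\in X$, and $C_x-N_x$ is a combination of the $N_{x'}$ with $x'<x$. Consequently
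\begin{equation}\label{clean}
N_y=C_y\quad\text{in }\cM .
\end{equation}
Let $\varphi$ be the functional ``coefficient of $C_y$'' on $\cH$. It factors through the antispherical module. Define $m$ on $\cW\rho$ by
\[
m(z\xi_0)=\varphi(H_zC_{w_J})\big|_{v=1}\qquad(z\in\cW).
\]
Then $m(\rho)=1$ and $m(w\xi)=\varepsilon(w)m(\xi)$ for $w\in W$. At $v=1$ we have $\varphi(H_z)=(-1)^{\ell(z)-\ell(y)}Q_{y,z}(1)$, where $Q_{y,z}$ is the inverse Kazhdan--Lusztig polynomial. As $y$ is longest in $yW_J$, \cite[Theorem 1.1]{KT} reads
\begin{equation}\label{KT}
\widehat R\,\ch L_\kappa(\g)=\sum_{\xi\in\Xi}m(\xi)\,E(\xi)\,e^{-\wt(\xi)\delta}.
\end{equation}

\subsection{Coherent sheaves on nilpotent cones}
Let $G$ be the adjoint group with maximal torus $T$, character lattice $\Gamma$ and root system $\Phi$, and let $\g_p$ be its Lie algebra. Levi subgroups of $G$ are always assumed to contain $T$; their centres are connected. Let $M$ be one of them, possibly $G$, with Lie algebra $\fm$, roots $\Phi_M$, Weyl group $W_M$ and nilpotent cone $\cN_M$.

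Let $v\in\CC^*$ act on $\fm$ by $v^2$. Denote by $\cK_M$ and $\overline\cK_M$ the Grothendieck groups of coherent sheaves on $\cN_M$ that are equivariant for $M\times\CC^*$ and for $M$. For $\lambda\in\Gamma$ let $I_M(\lambda)$ be the derived direct image of the line bundle of weight $\lambda$ on the Springer resolution. The $I_M(\lambda)$ with $\lambda$ dominant form a basis of both groups, over $\ZZ[v^{\pm1}]$ and $\ZZ$ respectively \cite{Os,Be09}. Thus $\overline\cK_M$ is the specialization of $\cK_M$ at $v=1$.

Resolving $\cF\in\cK_M$ on $\fm$ by sheaves $V\otimes\mathcal O_\fm$ gives a virtual character $k_\cF$ of $M\times\CC^*$. The Koszul resolution and Weyl's formula yield
\[
k_{I_M(\lambda)}=(1-v^{-2})^n\sum_{u\in W_M}u\Bigl(e^\lambda\prod_{\beta\in\Phi_M^+}\frac{1-v^{-2}e^{-\beta}}{1-e^{-\beta}}\Bigr).
\]
Hence $f_\cF=\bigl(k_\cF/(1-v^{-2})^n\bigr)|_{v=1}$ defines an injective map $\overline\cK_M\to\ZZ[\Gamma]$, which sends $I_M(\lambda)$ to $\sum_{u\in W_M}e^{u\lambda}$. In particular $I_M(u\lambda)=I_M(\lambda)$ in $\overline\cK_M$.

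Let $e\in\cN_M$ belong to an $\mathfrak{sl}_2$-triple with semisimple element $h$. Let $F_e$ be a maximal compact subgroup of the centralizer of the triple in $M$. All Haar measures have mass one. For $g\in F_e$ the element $(gv^{-h},v)$ fixes $e$. We say that $\cF$ is \emph{supported on} a closed invariant set if it is a combination of classes of sheaves on that reduced subvariety. If $\cF$ is supported on $\overline{Me}$, we write $\fib_e\cF(g,v)$ for the trace of $(gv^{-h},v)$ on its fibre at $e$.

We can compute $k_\cF(gv^{-h},v)$ as the trace on the derived fibre at the fixed point $e\in\fm$. The conormal space to the orbit is the centralizer $\fm^e$, twisted by $v^{-2}$. Therefore
\begin{equation}\label{trace}
k_\cF(gv^{-h},v)=\fib_e\cF(g,v)\,\det(1-gv^{-2-h}\mid\fm^e)
\end{equation}
when $\cF$ is supported on $\overline{Me}$. The left side is zero when $\cF$ is supported on a closed set not containing $e$.

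We also use that $k_\cF$ vanishes at the identity of $T\times\CC^*$ to order at least the codimension of the support in $\fm$ \cite[\S6.6]{CG}. So $f_\cF$ vanishes at $1\in T$ to order at least the codimension of the support in $\cN_M$.

\begin{theorem}[\cite{Lu89,Os,Be06,Be09}]\label{known}
Let $\cH_M$ be the Hecke algebra of the extended affine Weyl group $\Gamma\rtimes W_M$. There is a map $\pi:\cH_M\to\cK_M$, linear over the centre $R(M)[v^{\pm1}]$, with the following properties.
\begin{enumerate}
\item One has $\pi(H_sY)=\pi(YH_s)=-v\,\pi(Y)$ for simple reflections $s\in W_M$, and $\pi(H_{t_\lambda})=I_M(\lambda)$ for dominant $\lambda$.
\item Call $w$ minimal if it is shortest in $W_MwW_M$. The $\pi(C_w)$ with $w$ minimal form a basis of $\cK_M$, and the other $\pi(C_w)$ vanish.
\item There is an order-preserving bijection $\mathbf c\mapsto\OO_{\mathbf c}$ from two-sided cells to nilpotent orbits, and $\OO_{\mathbf c}$ has codimension $2\mathbf a(\mathbf c)$ in $\cN_M$. The Grothendieck group of $\overline\OO_{\mathbf c}$ embeds as the span of the $\pi(C_w)$ with $w\le_{LR}\mathbf c$, both in $\cK_M$ and in $\overline\cK_M$.
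\item For $e\in\OO_{\mathbf c}$ and minimal $w\in\mathbf c$, one has $\fib_e\pi(C_w)=\pm v^{\mathbf a(\mathbf c)}\chi_w$, where $w\mapsto\chi_w$ is a bijection onto the irreducible characters of $F_e$. If $w$ is a distinguished involution, the sign is $+$ and $\chi_w=1$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are in \cite[\S2]{Os}, where $v^{-1}$ plays the role of our $v$. Part (3) is \cite{Lu89} together with \cite[Theorem 4]{Be09}. Part (4) comprises the conjectures of \cite{Os}, proved in \cite[Corollary 1, Proposition 1]{Be09}; for the grading see \cite{Be06} and \cite[\S4]{AH}. These sources treat simple groups. The case of $M$ follows by passing to a finite central cover that is a product of a torus and simply connected simple groups. By (1),
\begin{equation}\label{piatone}
\pi(t_\lambda w)=\varepsilon(w)I_M(\lambda)\quad\text{at }v=1\qquad(\lambda\in\Gamma,\ w\in W_M).
\end{equation}

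\section{\texorpdfstring{The character of $L_\kappa(\g)$}{The character of the simple quotient}}

For a Levi subgroup $M$ with $\Phi_0\subset\Phi_M$, and for $\xi,\eta\in\rho+\Gamma$, put
\[
b_M(\xi,\eta)=\sum_{w\in W_0}\varepsilon(w)\,I_M(\xi-w\eta)\in\overline\cK_M .
\]
Then
\begin{equation}\label{fb}
f_{b_M(\xi,\eta)}=\sum_{u\in W_M/W_0}u(A_\xi A_{-\eta}).
\end{equation}
Let $\mathbf c$ be the two-sided cell of $w_J$ in $\cW$, and put $\OO=\OO_{\mathbf c}\subset\cN_G$. This orbit has codimension $2a$. Fix $e\in\OO$ and write $F=F_e$.

\begin{lem}\label{support}
There is an orbit $\OO_M$ of codimension $2a$ in $\cN_M$ whose closure supports all the classes $b_M(\xi,\eta)$.
\end{lem}

\begin{proof}
Let $\sigma=\sum_{w\in W_0}t_{\rho-w\rho}w$. By \eqref{piatone}, $b_M(\xi,\eta)=\pi(t_{\xi-\rho}\,\sigma\,t_{\rho-\eta})$. Since $\Phi_0\subset\Phi_M$, the element $\sigma$ is the sum over the stabilizer of $\rho$ in $\ZZ\Phi_M\rtimes W_M$. This stabilizer is conjugate to a finite standard parabolic subgroup whose longest element $w'$ has length $a$. So $\sigma$ is conjugate to $C_{w'}|_{v=1}$, and the two-sided ideal that it generates lies in the span of the $C_z$ with $z\le_{LR}w'$. Apply Theorem~\ref{known}(3).
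\end{proof}

For $Y,Y'\in\cM$ define
\[
B(Y,Y')=[W_J]^{-1}\pi(YY'^\flat)\in\cK_G .
\]
This is well defined by Theorem~\ref{known}(1) and the relation $C_{w_J}^2=[W_J]C_{w_J}$. It is supported on $\overline\OO$, because it lies in $\pi(\cH C_{w_J}\cH)$. Suppose that $z\xi_0=\xi\in\rho+\Gamma$. At $v=1$, the product $zC_{w_J}y^{-1}$ is the sum of the elements of $\cW$ sending $\rho$ to $\xi$. These are the $t_{\xi-w\rho}w$ with $w\in W_0$. Hence
\begin{equation}\label{Batone}
B(H_zC_{w_J},N_y)\big|_{v=1}=b_G(\xi,\rho).
\end{equation}

The next lemma is also proved in \cite[\S4]{JSW}. We give a short independent argument.

\begin{lem}\label{cell}
The element $y$ lies in $\mathbf c$.
\end{lem}

\begin{proof}
We have $y\le_{LR}w_J$. By \eqref{clean} and \eqref{Batone}, $|W_J|\,b_G(\rho,\rho)$ is the value of $\pi(C_yC_{y^{-1}})$ at $v=1$. If $y\notin\mathbf c$, this class is supported in codimension greater than $2a$. Then $f_{b_G(\rho,\rho)}$ vanishes at $1$ to order greater than $2a$.

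On the compact torus, however, \eqref{fb} writes this function as a sum of $W$-translates of $|A_\rho|^2$. As $\rho$ is regular, the lowest Taylor term of $A_\rho$ is a nonzero multiple of $\prod_{\beta\in\Phi_0^+}\beta$. The order of vanishing is therefore exactly $2a$.
\end{proof}

\begin{prop}\label{coefficient}
For every $Y\in\cM$,
\[
\varphi(Y)=v^{-a}\int_F\fib_eB(Y,N_y)\,dg .
\]
Moreover, $v^{-a}\fib_eB(N_y,N_y)$ is independent of $v$. For $\xi\in\rho+\Gamma$ one has
\begin{equation}\label{mfib}
m(\xi)=\int_F\fib_e b_G(\xi,\rho)\,dg .
\end{equation}
\end{prop}

\begin{proof}
It suffices to take $Y=C_x$ with $x\in X$. By \eqref{clean},
\[
B(C_x,N_y)=\sum_z\frac{h_{x,y^{-1},z}}{[W_J]}\,\pi(C_z).
\]
Each quotient is a Laurent polynomial, since $C_x\in\cH C_{w_J}$ and $C_{y^{-1}}\in C_{w_J}\cH$. Only minimal elements $z\in\mathbf c$ contribute to $\fib_e$. For these the quotient is invariant under $v\mapsto v^{-1}$ and has degree at most $\mathbf a(z)-a=0$. It is thus a constant, namely the coefficient of $v^a$ in $h_{x,y^{-1},z}$. With Theorem~\ref{known}(4) this proves the second assertion.

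Let $d$ be the distinguished involution in the right cell of $y$. It has the same left descents as $y$ and is an involution, so it is minimal. It lies in $\mathbf c$ by Lemma~\ref{cell}. By Theorem~\ref{known}(4), integration over $F$ retains only the term $z=d$, whose constant is $\delta_{x,y}=\varphi(C_x)$. This proves the first assertion, and \eqref{mfib} follows from \eqref{Batone}.
\end{proof}

It remains to compute the fibre in \eqref{mfib}. Call a pair of Levi subgroups $M'\subset M$ \emph{adapted} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] $\Phi_0\subset\Phi_M$ and $\Phi_0\cap\Phi_{M'}=\emptyset$.
\item[(A2)] For a regular nilpotent element $e_0$ of $\fm'$, the centralizer $Z_M(e_0)$ is connected and has dimension $n+2a$.
\end{enumerate}
The centre $T'$ of $M'$ is then a maximal torus of $Z_M(e_0)$. So a virtual character of $Z_M(e_0)$ is determined by its restriction to $T'$.

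Choose a parabolic subgroup $P$ with Levi factor $M$ and nilradical $\mathfrak n_P$. Recall from \cite{LS} that the $G$-orbit meeting $Me_0+\mathfrak n_P$ densely is called the induced orbit, and that induction preserves codimension in the nilpotent cone.

\begin{theorem}\label{main}
For every simple $\g$ and every level \eqref{level} there is an adapted pair. For any adapted pair the following hold.
\begin{enumerate}
\item For $\xi\in\rho+\Gamma$ there is a virtual character $\Theta_\xi$ of $Z_M(e_0)$ such that, for generic $g\in T'$,
\begin{equation}\label{Theta}
\Theta_\xi(g)=\frac{\sum_{u\in W_M/W_0}u(A_\xi A_{-\rho})(g)}{|W_{M'}|\,\det\bigl(1-g\mid\fm^{e_0}/(\fm')^{e_0}\bigr)} .
\end{equation}
\item The orbit $\OO$ is induced from $Me_0$. Take $e\in\OO\cap(e_0+\mathfrak n_P)$ and a maximal compact subgroup $F_P$ of $Z_P(e)$, and pull $\Theta_\xi$ back to $F_P$ along $P\to M$. Then
\[
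\ch L_\kappa(\g)=\frac1{\widehat R}\sum_{\xi\in\Xi}m(\xi)\,E(\xi)\,e^{-\wt(\xi)\delta},
\qquad m(\xi)=\int_{F_P}\Theta_\xi(g)\,dg .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Adapted pairs are constructed in Lemma~\ref{BCpair} and Proposition~\ref{other}. Fix one.

(1) We first show that $e_0\in\OO_M$. Take the $\mathfrak{sl}_2$-triple of $e_0$ inside $\fm'$, with semisimple element $h_0$. The pointwise stabilizer of $T'$ in $W_0$ is generated by the reflections in $\Phi_0\cap\Phi_{M'}$, so it is trivial. Hence a generic element $g$ of the compact part of $T'$ has trivial stabilizer in $W_0$. By linear independence of the characters of $\Gamma$ defined by the points $wg$, there is $\xi\in\rho+\Gamma$ with $(e^{-\rho}A_\xi)(g)\ne0$.

By \eqref{fb}, $f_{b_M(\xi,\xi)}(g)$ is a sum of nonnegative terms, one of which is positive. If $e_0$ were not in $\overline\OO_M$, the remark after \eqref{trace}, applied to a graded lift supported on $\overline\OO_M$, would make this value zero. So $e_0\in\overline\OO_M$, and (A2) gives $Me_0=\OO_M$.

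The space $(\fm')^{e_0}$ is the $T'$-fixed part of $\fm^{e_0}$. It has dimension $n$, and the eigenvalues of $2+h_0$ on it are twice the degrees of $W_{M'}$. The product of these degrees is $|W_{M'}|$. Divide \eqref{trace} by $(1-v^{-2})^n$ and let $v\to1$. For $\cF\in\overline\cK_M$ supported on $\overline\OO_M$ and $g\in T'$ we get
\[
f_\cF(g)=|W_{M'}|\,\det\bigl(1-g\mid\fm^{e_0}/(\fm')^{e_0}\bigr)\,\fib_{e_0}\cF(g).
\]
By \eqref{fb}, $\Theta_\xi=\fib_{e_0}b_M(\xi,\rho)$ satisfies \eqref{Theta}.

(2) Define $\operatorname{Ind}:\overline\cK_M\to\overline\cK_G$ as follows: pull back to $\cN_M+\mathfrak n_P$, extend equivariantly to $G\times^P(\cN_M+\mathfrak n_P)$, and push forward to $\cN_G$. By flat base change $\operatorname{Ind}I_M(\lambda)=I_G(\lambda)$. Hence $\operatorname{Ind}b_M(\xi,\rho)=b_G(\xi,\rho)$.

Let $\OO'$ be the orbit induced from $Me_0$. By (1), the class $b_G(\xi,\rho)$ is a direct image under the proper map
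\[
G\times^P(\overline{Me_0}+\mathfrak n_P)\longrightarrow\overline{\OO'} .
\]
Since $m(\rho)=1$, formula \eqref{mfib} forces $\OO\subset\overline{\OO'}$. Both orbits have codimension $2a$, so $\OO=\OO'$.

The source of this map is irreducible of dimension $\dim\OO$. The preimage of $\OO$ is therefore the single orbit $G/Z_P(e)$, a finite cover of $\OO$. Choosing the triple of $e$ so that $F_P\subset F$, we obtain
\begin{equation}\label{induced}
\fib_eb_G(\xi,\rho)=\operatorname{Ind}_{F_P}^F\Theta_\xi .
\end{equation}
Now use \eqref{KT}, \eqref{mfib} and Frobenius reciprocity.
\end{proof}

The term $\xi=\rho$ is $\ch V^\kappa(\g)$, so the other terms add up to $-\ch N_\kappa(\g)$. In many cases the coefficients are dimensions of spaces of invariants.

\begin{cor}\label{Levi}
Suppose that $\Phi_0=\Phi_M$ for a Levi subgroup $M$. Then $T\subset M$ is adapted, and $\OO$ is the Richardson orbit of $P$. The set $\Xi$ consists of the $\rho+\gamma$ with $\gamma\in\Gamma$ dominant for $M$, and
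\[
m(\rho+\gamma)=\dim V_M(\gamma)^{F_P},
\]
where $V_M(\gamma)$ is the simple $M$-module of highest weight $\gamma$.
\end{cor}

\begin{proof}
The pair is adapted with $e_0=0$, and \eqref{Theta} reads $\Theta_\xi=A_\xi A_{-\rho}/\prod_{\beta\in\Phi_0}(1-e^\beta)$. By Weyl's formula it is enough to show that $\langle\rho,\beta^\vee\rangle=1$ for the simple roots $\beta$ of $\Phi_0^+$.

As $\Phi_0$ is a Levi subsystem, there is a weight $\lambda$ of the root system $\Phi$ such that $\xi=\rho+\lambda$ pairs to $1$ with all these $\beta^\vee$. This $\lambda$ is an integral weight of $\g$, and $r^\vee(\lambda|\alpha)\in p\ZZ$ for $\alpha\in\Delta$. Evaluate the virtual character $E(\xi)/E(\rho)$ at $e^\mu\mapsto\exp(2\pi i\,r^\vee(\mu|\rho)/p)$. The result is the algebraic integer
\[
\lim_{t\to1}\prod_{\alpha\in\Delta^+}\frac{\sin(\pi t\,r^\vee(\xi|\alpha)/p)}{\sin(\pi t\,r^\vee(\rho|\alpha)/p)}
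=\pm\prod_{\beta\in\Phi_0^+}\frac{\langle\xi,\beta^\vee\rangle}{\langle\rho,\beta^\vee\rangle}.
\]
Every factor on the right is a rational number in $(0,1]$, so all of them equal $1$.
\end{proof}

At an admissible level $\Phi_0=\emptyset$ and $F_P=1$, so $m(\xi)=1$ for all $\xi\in\Xi$. This is the formula of \cite{KW88}. For $D_4$ at level $-2$ we have $\Phi_0=\{\pm\beta\}$ and $F_P=1$, so $m(\rho+\gamma)=\langle\gamma,\beta^\vee\rangle+1$. This is the linear coefficient found in \cite{KW18,BKK}.

\section{\texorpdfstring{Types $B_n$ and $C_n$}{Types B and C}}

We use the coordinates of \cite{JW}, in which $\rho=(n-\frac12,\dots,\frac12)$ in type $B_n$ and $\rho=(n,\dots,1)$ in type $C_n$. Put $l=p/2$ in type $B$ with $p$ even, and $l=p$ otherwise. In type $B$ with $p$ odd and in type $C$ with $p$ even, $\Phi/l$ is the standard root system of $\widetilde G=SO_{2n+1}$. In the other two cases it is that of $\widetilde G=Sp_{2n}$. Thus $\rho+\Gamma$ consists of the $\xi=\rho+l\gamma$ with $\gamma\in\ZZ^n$, where $\sum_i\gamma_i$ must be even if $\widetilde G=Sp_{2n}$.

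We sort the coordinates of $\gamma$ by the residues of $\rho$ modulo $l$. Let $j\in\rho_1+\ZZ$ with $0<j<l/2$. List the numbers $\pm\rho_i$ congruent to $j$ in decreasing order, and let $c_j$ be their number. Replacing each $\pm\rho_i$ by $\pm\gamma_i$ gives $\gamma^{(j)}\in\ZZ^{c_j}$. Let $\gamma'\in\ZZ^{n_0}$ and $\gamma''\in\ZZ^{n_1}$ be the subsequences of the $\gamma_i$ with $\rho_i\equiv0$ and $\rho_i\equiv l/2$, respectively. Put $x=\gamma''+(n_1-\frac12,\dots,\frac12)$.

We have $n_0=0$ in type $B$. In type $C$ we have $n_1=0$ for odd $p$, and $n_1-n_0\in\{0,1\}$ for even $p$. We distinguish five cases; the last column is explained below.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|c|c|c}
&\text{conditions}&\widetilde G&\text{columns of }\mathbf d_0&\psi_\gamma(g)\\ \hline
\mathrm{(a)}&B,\ 2\nmid p&SO_{2n+1}&2n_1+1&so_{\gamma''}(g_{2n_1+1})\\
\mathrm{(b)}&C,\ 2\nmid p&Sp_{2n}&2n_0&sp_{\gamma'}(g_{2n_0})\\
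\mathrm{(c)}&B,\ 2\mid p,\ n_1=0&Sp_{2n}&\text{none}&1\\
\mathrm{(d)}&C,\ 2\mid p&SO_{2n+1}&2n_1+1,\ 2n_0&sp_{\gamma'}(g_{2n_0})\,so_{\gamma''}(g_{2n_1+1})\\
\mathrm{(e)}&B,\ 2\mid p,\ n_1>0&Sp_{2n}&2n_1-1,\ 1&\sum_\mu sp_\mu(g')
\end{array}
\]
The weight $\rho+l\gamma$ lies in $\Xi$ if and only if each $\gamma^{(j)}$ is nonincre and $\gamma',\gamma''$ are partitions. In case (e) the condition on $\gamma''$ is replaced by $x_1>\dots>x_{n_1-1}>|x_{n_1}|$.

Let $\mathbf d$ be the Young diagram obtained from $\mathbf d_0$ by adding two columns of length $c_j$ for each $j$. Let $\widetilde F$ be the following compact group of block diagonal matrices indexed by the rows of $\mathbf d$. If there are $k$ rows of length $i$, their block is $O(k)$ when $i$ is odd and $\widetilde G$ is orthogonal, or when $i$ is even and $\widetilde G$ is symplectic. Otherwise it is $USp(k)$.

For $g\in\widetilde F$ and a column length $c$, let $g_c$ be the upper left $c\times c$ corner of $g$. In cases (a) and (d) we require $\det g=1$. In case (e) we require $g_1=1$, write $g_{2n_1-1}=\operatorname{diag}(1,g')$, and let $\mu$ in the table run over the partitions $(\mu_1,\dots,\mu_{n_1-1})$ with
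\begin{equation}\label{interlace}
x_k>\mu_k+n_1-k>|x_{k+1}|\qquad(1\le k<n_1).
\end{equation}
Finally, $s_\lambda$, $sp_\lambda$ and $so_\lambda$ denote the irreducible characters of the general linear, symplectic and odd special orthogonal groups, regarded as functions of the eigenvalues of a matrix.

\begin{theorem}\label{BC}
Let $\g$ be of type $B_n$ or $C_n$, and assume \eqref{level}. Then
\[
\ch L_\kappa(\g)=\frac1{\widehat R}\sum_{\xi=\rho+l\gamma\in\Xi}
\Bigl(\int_{\widetilde F}\psi_\gamma(g)\prod_js_{\gamma^{(j)}}(g_{c_j})\,dg\Bigr)E(\xi)\,e^{-\wt(\xi)\delta}.
\]
\end{theorem}

The theorem follows from Theorem~\ref{main} once Lemma~\ref{BCpair} and Proposition~\ref{BCtheta} are established.

Let $M$ be the image in $G$ of the Levi subgroup $\prod_jGL_{c_j}\times G_0$ of $\widetilde G$ defined by the above sorting. Here $G_0$ is the orthogonal or symplectic group of rank $n_0+n_1$. In cases (a)--(c) we have $\Phi_0=\Phi_M$, and we take $M'=T$.

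In case (d) the part of $\Phi_0$ in $G_0$ has type $B_{n_0}\times B_{n_1}$. We pair the $k$-th coordinates of these two factors for $k\le n_0$, and give $M'$ one factor $GL_2$ for each pair. In case (e) the part of $\Phi_0$ in $G_0$ has type $D_{n_1}$, and we give $M'$ one factor $Sp_2$, on the last coordinate of $G_0$. In all cases $e_0\in\operatorname{Lie}G_0$ has Jordan type $\mathbf d_0$.

\begin{lem}\label{BCpair}
The pair $M'\subset M$ is adapted, and $\OO$ has Jordan type $\mathbf d$. One can choose $P$ and $e$ so that $F_P=F$ is the image of $\widetilde F$, with the following properties. The component of $g\in\widetilde F$ in $GL_{c_j}$ is conjugate to $g_{c_j}$. Its component in $G_0$ acts on the multiplicity spaces of the rows of $\mathbf d_0$ by the corresponding blocks of $g$.
\end{lem}

\begin{proof}
Condition (A1) is clear, and so is (A2) in cases (a)--(c). We use the description of centralizers in \cite[\S6.1]{CM}. In case (d), $Z_{G_0}(e_0)$ has reductive part $Sp_{2n_0}\times SO_{2(n_1-n_0)+1}$ and dimension $n_0(2n_0+1)+n_1(2n_1+1)$. In case (e) it has reductive part $\{\pm1\}\times Sp_{2n_1-2}$ and dimension $n_1(2n_1-1)$. These are the dimensions of groups of types $B_{n_0}\times B_{n_1}$ and $D_{n_1}$. Both centralizers are connected modulo the centre of $G_0$, and the centre of $M$ is connected. This gives (A2).

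A diagram of the right size is a symplectic Jordan type if and only if its columns in positions $(1,2),(3,4),\dots$ have lengths of equal parity. For orthogonal types the positions are $(2,3),(4,5),\dots$. The numbers $\pm\rho_i$, together with $0$ in type $C$, form a progression of difference one, so the sizes of its residue classes differ by at most one. Hence $c_j\ge2n_0$ always, and $|c_j-2n_1|\le1$ in cases (a), (d) and (e). It follows that inserting any of the pairs of columns $c_j,c_j$ into $\mathbf d_0$ preserves the parity condition. No collapse then occurs in the induction rule \cite[Theorem 7.3.3]{CM}, and the induced orbit has type $\mathbf d$.

Let $e$ have type $\mathbf d$, and decompose the natural module into $\mathfrak{sl}_2$-strings, one for each row. The group $\widetilde F$ acts on the multiplicity spaces and maps onto $F$. Let $U$ be the span of the highest vectors of the first $c_j$ strings. These strings are longer than all the others by at least two. So $U$ is isotropic, killed by $e$, and stable under $\widetilde F$, with $g$ acting by $g_{c_j}$. The type of $e$ on $U^\perp/U$ is $\mathbf d$ with two columns $c_j$ removed.

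Repeat this for every $j$. We obtain an $\widetilde F$-stable isotropic flag, whose stabilizer is, after conjugation, the required $P$. Since $g_{c_j}$ is conjugate to its inverse transpose, it does not matter whether $GL_{c_j}$ is identified through $U$ or through its dual.
\end{proof}

\begin{prop}\label{BCtheta}
For $\xi=\rho+l\gamma\in\Xi$ and $g\in\widetilde F$, one has $\Theta_\xi(g)=\psi_\gamma(g)\prod_js_{\gamma^{(j)}}(g_{c_j})$. In particular $\Theta_\rho=1$.
\end{prop}

\begin{proof}
Formula \eqref{Theta} is a product over the factors $GL_{c_j}$ and $G_0$. On $GL_{c_j}$, and on $G_0$ in cases (a)--(c), the vector $\rho/l$ is the Weyl vector up to a central shift. The corresponding factor of \eqref{Theta} is then Weyl's character formula. It remains to treat $G_0$ in cases (d) and (e); we now write $A_\xi$ for that factor alone.

\smallskip\noindent\textbf{Case (d).}
A point of $T'$ has coordinates $(t_1,\dots,t_{n_0};t_1,\dots,t_{n_1})$. A coset in $W_M/W_0$ amounts to a choice of $n_0$ of these coordinates. Its term vanishes unless the two copies of each $t_k$, $k\le n_0$, are separated. There remain $2^{n_0}=|W_{M'}|$ terms, each equal to $A_\xi A_{-\rho}$.

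Here $\rho/l=(n_0,\dots,1;n_1-\frac12,\dots,\frac12)$, so $A_\rho$ is the product of the Weyl denominators of $Sp_{2n_0}$ and $SO_{2n_1+1}$. Let $U_2$ and $U_1$ be the multiplicity spaces of the rows of $\mathbf d_0$ of lengths $2$ and $1$. As a $T'$-module, the centralizer of $e_0$ in $\operatorname{Lie}G_0$ is
\[
S^2U_2\oplus\Lambda^2U_2\oplus(U_2\otimes U_1)\oplus\Lambda^2U_1=S^2U_2\oplus\Lambda^2(U_2\oplus U_1).
\]
Its nonzero weights are the roots of $Sp_{2n_0}$ and of $SO_{2n_1+1}$. The determinant in \eqref{Theta} is therefore $A_\rho A_{-\rho}$, and the factor equals $A_\xi/A_\rho=sp_{\gamma'}\,so_{\gamma''}$.

\smallskip\noindent\textbf{Case (e).}
A point of $T'$ has coordinates $(t_1,\dots,t_{n_1-1},1)$. The numerator of \eqref{Theta} has $2=|W_{M'}|$ equal terms. With $t_{n_1}=1$ we have $A_\xi=\frac12\det(t_i^{x_k}+t_i^{-x_k})$. Subtract from each column the next one, and expand along the last row. This gives
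\[
A_\xi=\prod_{i<n_1}(t_i^{1/2}-t_i^{-1/2})\sum_\mu\det\bigl(t_i^{\mu_k+n_1-k}-t_i^{-(\mu_k+n_1-k)}\bigr)_{i,k<n_1},
\]
with $\mu$ as in \eqref{interlace}. For $\xi=\rho$ only $\mu=0$ occurs.

The nonzero weights of $T'$ on the centralizer of $e_0$ are the roots of $Sp_{2n_1-2}$ and the $t_i^{\pm1}$. So the determinant in \eqref{Theta} is again $A_\rho A_{-\rho}$, and the factor equals $A_\xi/A_\rho=\sum_\mu sp_\mu$.

\smallskip
In both cases Lemma~\ref{BCpair} identifies the eigenvalues at which these characters are evaluated.
\end{proof}

We compare three instances of Theorem~\ref{BC} with the special cases listed in \cite{JW}.

In type $B_n$ with $p=2$ we are in case (e), with $n_1=n$ and $\widetilde F=USp(2n-2)$. The integral is $1$ if $\mu=0$ satisfies \eqref{interlace}, and $0$ otherwise. The parity condition on $\gamma$ fixes the sign of $x_n$, and we find
\begin{equation}\label{B2}
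\widehat R\,\ch L_\kappa(\g)=\sum_{k\ge0}(-1)^kE(\rho+ke_1)\,e^{-qk(k+2n-1)\delta/2}.
\end{equation}
The term $k=1$ is the minimal singular vector, of weight $e_1$ and conformal weight $qn$.

In type $B_n$ with $p=4$ we have $\mathbf d=(2^n)$ and $\widetilde F=O(n)$. The coefficient is $1$ if $\xi\in\rho+4\ZZ^n$, and $0$ otherwise. The weight $\xi=\rho+4e_2$ gives $-E(\rho+3e_1+e_2)$ in conformal weight $q(2n+1)$, again as in \cite{JW}.

In type $C_4$ with $p=5$ we have $\mathbf d=(4,4)$ and $\widetilde F=O(2)$. The choice $\gamma^{(1)}=\gamma^{(2)}=(1,1)$ gives $-E(\rho+3e_1+3e_2)$ in conformal weight $6q$. This is the entry $(p,n)=(5,4)$ of \cite{JW}.

\section{The remaining types}

\begin{prop}\label{other}
An adapted pair exists in types $A$, $D$, $E$, $F$ and $G$.
\end{prop}

\begin{proof}
By Corollary~\ref{Levi} we may assume that $\Phi_0$ is not a Levi subsystem. This excludes type $A$.

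\smallskip\noindent\textbf{Case 1.} Type $D_n$.
Let $n_0$ and $n_1$ count the coordinates of $\rho=(n-1,\dots,0)$ congruent to $0$ and $p/2$ modulo $p$. Then $\Phi_0$ is the product of $D_{n_0}\times D_{n_1}$ and factors of type $A$. It is a Levi subsystem unless $p$ is even and $n_1\ge2$, in which case $n_0-n_1\in\{0,1\}$.

Let $M$ have the same factors of type $A$ and one factor $D_{n_0+n_1}$. Form $n_1$ disjoint pairs of coordinates, each with one member from either class. Give $M'$ a factor $D_2$ on one pair and a factor $GL_2$ on each of the others. Then (A1) holds, and $e_0$ has Jordan type $(3,2^{2n_1-2},1^{2(n_0-n_1)+1})$. By \cite[\S6.1]{CM}, its centralizer in $SO_{2(n_0+n_1)}$ is connected modulo $\pm1$ and has dimension $n_0(2n_0-1)+n_1(2n_1-1)$. This is (A2).

\smallskip\noindent\textbf{Case 2.} The pairs $(\g,p)$ in the following table.
\[
\renewcommand{\arraystretch}{1.15}
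\begin{array}{cccc|cccc}
\g&p&a&M'&\g&p&a&M'\\ \hline
G_2&2&2&\widetilde A_1&E_7&2&28&4A_1\\
G_2&3&3&A_1&E_7&3&18&2A_2+A_1\\
F_4&2&16&A_1&E_7&4&13&A_3+A_2+A_1\\
F_4&3&6&\widetilde A_2+A_1&E_8&2&56&4A_1\\
F_4&4&7&A_2+\widetilde A_1&E_8&3&36&2A_2+2A_1\\
E_6&2&16&3A_1&E_8&4&26&2A_3\\
E_6&3&9&2A_2+A_1&E_8&5&20&A_4+A_3\\
&&&&E_8&8&11&A_7
\end{array}
\]
Take $M=G$, and let $M'$ be a standard Levi subgroup of the given type, where a tilde marks short roots of $\Phi$. Every positive root $p_\alpha\alpha$ of $M'$ satisfies $0<r^\vee(\rho|\alpha)<p$, which gives (A1).

In type $E$ one has $a=\sum_i\lfloor m_i/p\rfloor$, where the $m_i$ are the exponents. For $G_2$ and $F_4$ the value of $a$ is read from the lists in Case~3. By the tables of \cite[\S8.4]{CM}, the orbit with Bala--Carter label $M'$ has dimension $|\Phi|-2a$ and a connected centralizer in the adjoint group. This is (A2).

It remains to show that $\Phi_0$ is a Levi subsystem for every exceptional pair outside the table.

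\smallskip\noindent\textbf{Case 3.} Types $G_2$ and $F_4$.
For $G_2$ the values of $r^\vee(\rho|\alpha)$ on $\Delta^+$ are $1,3,4,5,6,9$. So $a\le1$ for $p\ge4$. For $F_4$ the values on the short and on the long roots are
\[
1,1,2,3,4,5,5,6,7,9,10,11\qquad\text{and}\qquad2,2,4,4,6,6,8,8,10,12,14,16 .
\]
For $p=5,6,7,8,10$, the roots of $\Delta$ with value divisible by $p$ form systems of types $\widetilde A_2+A_1$, $A_2+\widetilde A_1$, $A_1+\widetilde A_1$, $A_2$ and $A_1+\widetilde A_1$. In $F_4$ every subsystem of one of these types is a Levi subsystem. For the other $p\ge5$ we have $a\le1$.

\smallskip\noindent\textbf{Case 4.} Type $E$.
Let $\mathsf n_i$ be the marks of the extended Dynkin diagram. The affine coordinates of the integral weight $\xi_0$ are integers $k_i\ge0$ with $\sum_i\mathsf n_ik_i=p$. The system $\Phi_0$ is conjugate to the one generated by $J=\{i:k_i=0\}$. The quotient of the root lattice by the span of $J$ has torsion subgroup of order $\gcd(\mathsf n_i:i\notin J)$. If this is $1$, then $\Phi_0$ is a Levi subsystem.

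Otherwise a prime $r$ divides $p$ and all $\mathsf n_i$ with $i\notin J$. Then $J$ contains the nodes with marks prime to $r$. These form a diagram $4A_1$, $3A_2$ or $2A_4$ for $r=2,3,5$. They span a sublattice of index $r$ in the root lattice of a Levi subsystem, of type $D_4$, $E_6$ or $E_8$ respectively. So $\Delta$ has a subsystem of this type in which all heights are multiples of $p/r$. Its highest root has height at least $5p/2$, $11p/3$ or $29p/5$.

Outside the table this leaves only
\[
(\g,p)=(E_6,4),\ (E_7,6),\ (E_8,6),\ (E_8,10),\qquad\text{with }a=7,\ 7,\ 16,\ 8 .
\]
In these four cases, delete from the extended diagram any set of nodes whose marks are divisible by $r$ and have sum at most $p$. The smallest root systems that can remain are $A_3+2A_1$, $A_3+2A_1$, $A_5+2A_1$ and $A_3+3A_1$. They have $8$, $8$, $17$ and $9$ positive roots. Each number exceeds $a$, a contradiction.
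\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{\texorpdfstring{Homology of $L_\kappa(\g)$}{Homology of the simple quotient}}

Write $H_i=H_i(\widehat\g_-,L_\kappa(\g))$, and for a dominant integral weight $\nu$ put
\[
P_\nu(v)=\sum_{i\ge0}[H_i:L_\g(\nu)]\,v^i .
\]
These multiplicities are the dimensions of the groups $\operatorname{Ext}^i$ from $L_\kappa(\g)$ to dual Weyl modules in the parabolic category $\mathcal O$. They vanish unless $\nu+\rho=x\xi_0$ for some $x\in X$, and then $L_\g(\nu)$ occurs only in conformal weight $\wt(\nu+\rho)$. In that case
\begin{equation}\label{Gruber}
P_\nu(v)=(-1)^{\ell(x)-\ell(y)}\varphi(N_x).
\end{equation}
This is Gruber's formula \cite[Theorems 3.3 and A.1]{Gr}, carried to rational levels by Fiebig's equivalence \cite{Fi}; see the proof of \cite[Proposition 3.5]{JSW}.

For a nilpotent element $e'\in\g_p$ with semisimple element $h'$, let $\g_p^{e'}(i)$ be the $i$-eigenspace of $h'$ on the centralizer of $e'$. It is a self-dual $F_{e'}$-module. Put
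\[
D_{e'}(g)=\prod_{i\ge1}\det\bigl(1-v^ig\mid\g_p^{e'}(i)\bigr)\qquad(g\in F_{e'}).
\]

\begin{theorem}\label{homology}
Let $\g$ be simple, assume \eqref{level}, and keep the notation of Theorem~\ref{main}.
\begin{enumerate}
\item With $\xi^+$ the dominant $W$-conjugate of $\xi$,
\[
\bigoplus_{i\ge0}H_i\cong\bigoplus_{\xi\in\Xi}L_\g(\xi^+-\rho)^{\oplus|m(\xi)|}.
\]
\item As power series in $v$,
\[
\sum_\nu P_\nu(v)^2=\int_{F_P}\frac{\Theta_\rho(g)}{D_e(g)}\,dg .
\]
In types $B$ and $C$ the right side is the Hilbert series of $S\bigl(\bigoplus_{i\ge1}\g_p^e(i)\bigr)^F$.
\item Every $H_i$ is finite-dimensional.
\end{enumerate}
\end{theorem}

The proof uses two lemmas. For $\cF\in\cK_G$, let $\tau(\cF)\in\ZZ[v^{\pm1}]$ be the graded dimension of the space of $G$-invariant global sections.

\begin{lem}\label{orthonormal}
The basis $\{N_x\}$ of $\cM$ is orthonormal for $\langle Y,Y'\rangle=v^{-a}\tau(B(Y,Y'))$.
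\end{lem}

\begin{proof}
For dominant $\lambda$ one has $\tau(I_G(\lambda))=\delta_{\lambda,0}$, since this is Lusztig's graded multiplicity of the weight $\lambda$ in the trivial module. By Theorem~\ref{known}(1), $\tau\pi(H_w)$ is therefore $(-v)^{\ell(w)}$ for $w\in W$, and $0$ otherwise.

Let $z,z'$ be shortest in $Wz,Wz'$, and let $w\in W$. The coefficient of $H_w$ in $H_zH_{z'^{-1}}$ equals that of $1$ in $H_{w^{-1}z}H_{z'^{-1}}$, which is $\delta_{w^{-1}z,z'}$. Hence $\tau\pi(H_zH_{z'^{-1}})=\delta_{z,z'}$. Since $N_x=\sum_{u\in W_J}v^{a-\ell(u)}H_{xw_Ju}$, we get $\tau\pi(N_xN_{x'}^\flat)=v^a[W_J]\,\delta_{x,x'}$.
\end{proof}

The next lemma is a form of the antispherical Plancherel formula of Heckman and Opdam \cite{HO}. The idea of deriving such formulas from the stratification by nilpotent orbits is due to Kazhdan and Okounkov \cite{KO}.

\begin{lem}\label{plancherel}
For $\cF\in\cK_G$ and real $0<v<1$,
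\[
\tau(\cF)=\sum_{e'}\int_{F_{e'}}\frac{k_\cF(gv^{-h'},v)\,D_{e'}(g)}{\det(1-gv^{-2-h'}\mid\g_p^{e'})}\,dg ,
\]
where $e'$ runs over representatives of the nilpotent orbits.
\end{lem}

\begin{proof}
Let $\OO'=Ge'$ have codimension $c$ in $\g_p$, and let $\mathsf N$ be its normal space at $e'$. The only nonzero local cohomology sheaf of $V\otimes\mathcal O_{\g_p}$ along $\OO'$ lies in degree $c$. It has an increasing exhaustive filtration whose quotients are the bundles on $\OO'$ with fibres $V\otimes\det\mathsf N\otimes S^j\mathsf N$, $j\ge0$.

The invariant cohomology of the bundle with fibre $U$ is $H^*(\mathfrak u,U)^{F_{e'}}$, where $\mathfrak u=\bigoplus_{i\ge1}\g_p^{e'}(i)$. Its Euler characteristic is $\int_{F_{e'}}\ch(U)\,D_{e'}\,dg$. All weights of $\CC^*$ on $\mathsf N$ are positive, so only finitely many $j$ contribute to each power of $v$.

Now sum over $j$ and use $(-1)^c\det\mathsf N/\det(1-\mathsf N)=1/\det(1-\mathsf N^*)$. We find that the term indexed by $e'$, expanded in $\ZZ((v))$, is the Euler characteristic of the invariant local cohomology along $\OO'$. This holds for the sheaves $V\otimes\mathcal O_{\g_p}$, and by finite resolutions for every equivariant coherent sheaf on $\g_p$.

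For a sheaf supported on $\cN_G$, the long exact sequences of local cohomology show that these terms add up to $\tau$. All the expansions converge for $0<|v|<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homology}]
Part (1) is \eqref{Gruber} at $v=1$.

For (2), fix a real number $0<v<1$. Let $\Omega_{e'}\subset T/W$ be the set of conjugacy classes of the elements $gv^{-h'}$ with $g\in F_{e'}$. These compact sets are pairwise disjoint, because the polar decomposition recovers the class of $h'$, and hence the orbit of $e'$. Let $\Omega$ be their union.

Since $gv^{-h'}$ is conjugate to $gv^{h'}$, each $\Omega_{e'}$ is stable under inversion, and on $\Omega$ the complex conjugate of $\ch V$ is $\ch V^*$. The eigenvalues of $gv^{-h}$ on $\g_p$ determine those of $g$ on each eigenspace of $h$, and hence on each $\g_p^e(i)$. So $D_e$ descends to a continuous function on $\Omega_e$, which is positive and invariant under inversion. Define $\zeta:\Omega\to\mathbb R$ to be $1/D_e$ on $\Omega_e$ and $0$ elsewhere.

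By the Stone--Weierstrass theorem, $\zeta$ is a uniform limit of linear combinations $z_k$ of characters of $G$. After averaging over inversion and taking real parts, we may assume that $z_k$ is a real combination of elements $\ch V+\ch V^*$. Regard $z_k$ as a central element of the specialized Hecke algebra. On the centre, $\flat$ acts by $V\mapsto V^*$, so $z_k^\flat=z_k$. Hence
\[
B(Yz_k,Y')=B(Y,Y'z_k)=z_kB(Y,Y').
\]

Put $Y_k=N_yz_k$, and view it in the Hilbert space with orthonormal basis $\{N_x\}$. By Lemmas~\ref{orthonormal} and~\ref{plancherel}, $\|Y_k-Y_{k'}\|^2$ is the integral of $(z_k-z_{k'})^2$ against a fixed finite measure on $\Omega$. So $(Y_k)$ converges to some $Y_\infty$. The same lemmas, together with \eqref{trace} and Proposition~\ref{coefficient}, give
\begin{align*}
\langle N_x,Y_\infty\rangle&=v^{-a}\int_F\fib_eB(N_x,N_y)\,\zeta D_e\,dg=\varphi(N_x),\\
\|Y_\infty\|^2&=v^{-a}\int_F\fib_eB(N_y,N_y)\,\zeta^2D_e\,dg=\int_F\frac{\fib_eb_G(\rho,\rho)}{D_e}\,dg .
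\end{align*}
The last equality uses \eqref{Batone} and the independence of $v$ in Proposition~\ref{coefficient}. Parseval's identity, \eqref{Gruber} and \eqref{induced} now give (2) for every real $0<v<1$.

The $P_\nu$ have nonnegative coefficients, and the right side of (2) is holomorphic for $|v|<1$. So (2) is an identity of power series with finite coefficients. In types $B$ and $C$ we have $F_P=F$ and $\Theta_\rho=1$, by Lemma~\ref{BCpair} and Proposition~\ref{BCtheta}, and the integral is Molien's formula.

Finally, the coefficient of $v^{2i}$ in (2) is at least $\sum_\nu[H_i:L_\g(\nu)]^2$. This proves (3).
\end{proof}

For example, take type $B_n$ with $p=2$. Then $\g_p^e(1)$ is the natural module of $F=USp(2n-2)$, $\g_p^e(2)=\CC e$, and there are no higher pieces. So the series in (2) is $1/(1-v^2)$. By \eqref{B2} and part (1), each $L_\g(ke_1)$ occurs exactly once in the total homology, and nothing else occurs. Hence every $H_i$ is irreducible. The lowest conformal weight strictly increases along a minimal free resolution over $U(\widehat\g_-)$, and therefore
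\[
H_i(\widehat\g_-,L_\kappa(\g))\cong L_\g(ie_1)\qquad\text{for all }i\ge0 .
\]

\end{document}
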